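\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\M}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}
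\newcommand{\Area}{\operatorname{Area}}

\title{Ax--Schanuel for the Mandelbrot set and for families of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Ax--Schanuel theorem for the Riemann map $\Psi_\M$ of the complement of the Mandelbrot set: for distinct non-constant holomorphic functions $h_1,\dots,h_n$, the field generated by the $h_i$ and the $\Psi_\M(h_i)$ has transcendence degree at least $n+\rank(h_1,\dots,h_n)$. More generally, we prove this inequality for the B\"ottcher coordinates of active marked points in arbitrary one-parameter algebraic families of non-exceptional polynomials, provided that no two of the polynomials are intertwined. The arguments need not be algebraic, and nothing is assumed about the topology of the Julia sets or of the bifurcation loci.
\end{abstract}
\maketitle

\section{Introduction}

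Let $g$ be a monic polynomial of degree $d\ge2$, with escape rate $G_g(w)=\lim_k d^{-k}\log^+|g^k(w)|$. Near infinity there is a unique holomorphic function $\Phi_g(w)=1/w+O(w^{-2})$ with $\Phi_g\circ g=\Phi_g^d$. This is the B\"ottcher coordinate; it satisfies $|\Phi_g|=e^{-G_g}$, and we write $\Psi_g$ for its inverse. We call $g$ \emph{exceptional} if it is affinely conjugate to $w^d$ or, up to sign, to a Chebyshev polynomial. For all other $g$ the function $\Psi_g$ is transcendental \cite{BB}. Saleh \cite{Sal} proposed to study $\Psi_g$ as a dynamical counterpart of the exponential. He conjectured an analog of Ax's theorem \cite{Ax}, and proved it for algebraic arguments when the Julia set is disconnected.

In the classical theory, the step beyond the exponential is the uniformization of moduli spaces, beginning with the theorem of Pila and Tsimerman for the $j$-function \cite{PT}. The dynamical counterpart of $j$ is the conformal isomorphism
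\[
\Psi_\M\colon\D\longrightarrow\widehat\C\setminus\M,\qquad \Psi_\M^{-1}(c)=\Phi_{w^2+c}(c),
\]
of Douady and Hubbard \cite{DH}, where $\M$ is the Mandelbrot set. Our first result is the Ax--Schanuel theorem for this map.

\begin{theorem}\label{thm:M}
Let $D$ be a connected complex manifold, and let $h_1,\dots,h_n\colon D\to\D\setminus\{0\}$ be pairwise distinct non-constant holomorphic functions. Then
\[
\trdeg_\C\C\bigl(h_1,\dots,h_n,\Psi_\M(h_1),\dots,\Psi_\M(h_n)\bigr)\ \ge\ n+\rank(h_1,\dots,h_n).
\]
\end{theorem}

This contains an Ax--Lindemann--Weierstrass theorem and a classification of bialgebraic sets. An \emph{algebraic branch} is an irreducible analytic germ whose Zariski closure has the same dimension. A subvariety of $\C^n$ is \emph{diagonal} if it is defined by equations of the forms $x_i=x_j$ and $x_i=\text{constant}$.

\begin{corollary}\label{cor:ALW}
The image of an algebraic branch under the coordinatewise action of $\Psi_\M$ or of $\Psi_\M^{-1}$ has diagonal Zariski closure. In particular, the image is again an algebraic branch exactly when the branch is a germ of a diagonal subvariety.
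\end{corollary}

\begin{corollary}\label{cor:rays}
If an analytic arc in $\C\setminus\M$ and its preimage under $\Psi_\M$ both lie in real algebraic curves, then the arc lies in $\R$. Thus no equipotential of $\M$, and no external ray other than the two real ones, contains a real algebraic arc.
\end{corollary}

We deduce Theorem \ref{thm:M} from a theorem about all one-parameter families. A \emph{dynamical pair} $(f,a)$ over a smooth irreducible affine curve $X$ consists of a monic polynomial $f\in\C[X][w]$ of degree $d\ge2$ and a marked point $a\in\C[X]$. Put
\[
G(t)=G_{f_t}(a(t)),\qquad \Omega=\{t\in X: G(t)>0\}.
\]
The pair is \emph{active} if $G$ is not constant, and \emph{non-exceptional} if $f_t$ is exceptional for only finitely many $t$. A \emph{B\"ottcher function} of the pair is a local holomorphic function $\phi$ on $\Omega$ with $|\phi|=e^{-G}$. Up to a constant factor, it is a branch of $\Phi_{f_t}(f_t^k(a(t)))^{1/d^k}$ for large $k$.

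The role of isogeny is played by the following relation (see \cite{FG}). Two polynomials $g_1,g_2$ are \emph{intertwined} if, for some $k,l\ge1$, the map $(g_1^k,g_2^l)$ preserves an irreducible curve in $\C^2$ other than a horizontal or vertical line.

\begin{theorem}\label{thm:main}
For $1\le i\le n$, let $(f_i,a_i)$ be an active non-exceptional dynamical pair, of any degree, over a curve $X_i$. Let $D$ be a connected complex manifold, let $t_i\colon D\to\Omega_i$ be non-constant holomorphic maps, and let $z_i$ be holomorphic functions on $D$ with $|z_i|=e^{-G_i\circ t_i}$. Let $V$ be the Zariski closure of the image of $(t_1,z_1,\dots,t_n,z_n)$. Then
\[
\dim V\ \ge\ n+\rank(t_1,\dots,t_n),
\]
unless there are $i\ne j$ such that $f_{i,t_i(x)}$ and $f_{j,t_j(x)}$ are intertwined for very general $x\in D$.
\end{theorem}

Taking all the $t_i$ equal gives the algebraic independence of B\"ottcher values over function fields.

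\begin{corollary}\label{cor:values}
Let $(f_i,a_i)$, $1\le i\le n$, be active non-exceptional pairs over the same curve $X$, such that the $f_{i,t}$ are pairwise non-intertwined for very general $t$. On any disk in $\bigcap\Omega_i$, their B\"ottcher functions are algebraically independent over $\C(X)$.
\end{corollary}

\begin{remark}
Constant families $f_t=g$ with $a(t)=t$ are allowed in Theorem \ref{thm:main}. So the Ax--Schanuel inequality holds jointly for $\Psi_{g_1},\dots,\Psi_{g_m}$, when the $g_i$ are non-exceptional and pairwise non-intertwined, and it persists when one adds copies of $\Psi_\M$ with distinct arguments.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} concerns moduli. It makes no assertion about several marked points of one polynomial, which is the setting of the conjecture in \cite{Sal}, and it does not involve derivatives.
\end{remark}

\subsection{Related dynamical results}
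For fixed polynomials, Nguyen \cite{Ngu} studied the algebraic independence of $\Psi_{g_1}(z),\dots,\Psi_{g_n}(z)$ at a common argument. Schmidt \cite{Sch} and Saleh and Yap \cite{SY} treated two B\"ottcher coordinates with monomial arguments. Saleh \cite{Sal} classified the bialgebraic sets of one polynomial under a topological hypothesis on its Julia set. Xie \cite{Xie} determined when a product of B\"ottcher values is algebraic.

In parameter space, monomial relations between two B\"ottcher functions on an algebraic curve are central to work on the dynamical Andr\'e--Oort conjecture \cite{BD,GKNY,FG}. See \cite{JX1,JX3} for that conjecture for rational maps. Theorem \ref{thm:main} treats arbitrary algebraic relations among any number of B\"ottcher functions, along arbitrary analytic sets. We know of no earlier theorem of Ax--Schanuel or Ax--Lindemann type for a dynamical parameter space.

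\subsection{Other Ax--Schanuel theorems}
The proofs in \cite{Ax,PT,MPT} rest on a differential equation, and the last two also on a large discrete group. The proofs in \cite{Sal} rest on the equation $\Psi_g(z^d)=g(\Psi_g(z))$. The map $\Psi_\M$ is injective, and by Theorem \ref{thm:M} it satisfies no algebraic functional equation of that kind. A functional equation appears only in the limit, when one zooms in at a typical boundary point.

\subsection{Proof strategy for Theorem \ref{thm:main}}
A minimal counterexample gives an analytic curve $C$ in a variety of dimension at most $n$, along which $z_i$ is a B\"ottcher function of $t_i$. We run Brownian motion on $C$. It converges to a point at which $G_i=0$ for $i$ in a non-empty set $I$.

The main difficulty is that $C$ is transcendental, so that the coordinates might reach their bifurcation loci at unrelated speeds. We use the minimality of the counterexample to prove a boundary Harnack principle: for a suitable $I$, the ratios $G_i/G_j$ with $i,j\in I$ stay bounded and vary more and more slowly (Proposition \ref{prop:harnack}). The potential theory here is in the spirit of Na\"im and Doob \cite{Nai,Doo}.

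We then zoom in at the end of the path. The similarity between parameter space and dynamical space goes back to Tan Lei \cite{Tan}; for typical parameters see \cite{GS,Smi,JX1}. The weak form that we need follows from counting inverse branches as in \cite{Lyu}. In the limit we find an analytic relation between landing points of external rays of fixed polynomials, whose angles move linearly.

Proposition \ref{prop:landing} excludes such relations. A relation with three or more terms would determine an affine structure on a Julia set, an idea that comes from Sullivan's rigidity theorem for repellers \cite{Sul}. A relation with two terms is handled by an auxiliary polynomial, as in Mahler's method, and by the theorem of Medvedev and Scanlon \cite{MS}. This last step is close to the rigidity results of \cite{DFG,JX2,BH}.

\subsection{Notations and conventions}
We write $\D(w,\rho)$ for a disk, $\T=\R/2\pi\Z$, $[n]=\{1,\dots,n\}$ and $\ii=\sqrt{-1}$. The rank of a holomorphic map is its generic rank. \emph{Very general} means outside a countable union of proper analytic subsets. A \emph{local hypersurface} is the zero set of a non-zero holomorphic function on a connected open set. We use freely that a holomorphic image of Brownian motion is a time-changed Brownian motion, and that points are polar; see \cite{Doo}.

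\subsection{Outline of the paper}
Section \ref{sec:rays} collects what we need about external rays and inverse branches. Section \ref{sec:landing} treats relations between landing points. In Section \ref{sec:reduction} we set up a minimal counterexample, and in Section \ref{sec:BM} we study its boundary behavior. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the results on the Mandelbrot set in Section \ref{sec:M}.

\section{External rays and inverse branches}\label{sec:rays}

\subsection{External rays}
Let $g$ be monic of degree $d\ge2$. The function $\psi_g(u)=\Psi_g(e^{-u})$ is defined when $\re u$ is large. Continue it to the left along each horizontal line, stopping if it runs into a critical point of $G_g$. The resulting domain is the right half-plane minus countably many horizontal slits issuing from the imaginary axis. The following is standard; see \cite[Appendix A]{GM}.

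\begin{fact}\label{fact:rays}
The function $\psi_g$ is $2\pi\ii$-periodic and injective modulo $2\pi\ii$. It satisfies $G_g(\psi_g(u))=\re u$ and $g(\psi_g(u))=\psi_g(du)$. For $0<x\le1$, the line $\re u=x$ meets $O(1/x)$ slits modulo $2\pi\ii$, and the rest of this line is mapped onto the level curve $\{G_g=x\}$ minus a finite set.
\end{fact}

Let $\ell_g(r,\theta)$ be the length of the \emph{tail} $\psi_g((0,r]+\ii\theta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tail}
\int_\T\ell_g(r,\theta)^2\,d\theta\le r\Area\{0<G_g<r\}=o(r)\qquad(r\to0).
\end{equation}
So the landing point $\gamma_g(\theta)=\lim_{x\to0}\psi_g(x+\ii\theta)$ exists for almost every $\theta$, and $g(\gamma_g(\theta))=\gamma_g(d\theta)$. The map $\gamma_g$ sends normalized Lebesgue measure to $\mu_g=dd^cG_g=\lim_{r\to0}dd^c\max(G_g,r)$, which has no atoms. Given polynomials $g_i$ indexed by a finite set $S$, we abbreviate $\psi_{g_i},\gamma_{g_i}$ to $\psi_i,\gamma_i$ and put $\gamma(c)=(\gamma_i(c_i))_{i\in S}$ for $c\in\T^S$.

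The next lemma carries a local relation in the basins of infinity down to the Julia sets.

\begin{lemma}\label{lem:descent}
Given monic $g_i$ for $i\in S$, $\lambda\in\R_{>0}^S$ and $\rho>0$, there are arbitrarily small $r>0$ with the following property. Suppose that $G_{g_i}(v_i)=\lambda_ir$ for all $i$. Then $v_i$ is not a critical point of $G_{g_i}$, so there is a unique holomorphic germ $w_i$ with
\[
w_i(0)=v_i,\qquad G_{g_i}(w_i(u))=\lambda_i(r+\re u).
\]
If $H$ is holomorphic on $\prod\D(v_i,\rho)$ and $H(w(u))\equiv0$, then there is $c\in\T^S$ such that $H(\gamma(c+\lambda\theta))=0$ for a set of real $\theta$ of positive measure.
\end{lemma}

\begin{proof}
The positive critical values of $G_{g_i}$ lie in finitely many geometric progressions. So there are $\kappa>0$ and arbitrarily small $r$ such that, for each $i$, none of them is within $\kappa\lambda_ir$ of $\lambda_ir$. Then $w_i$ extends to a covering of an annulus by the strip $|\re u|<\kappa r$. An iterate of $g_i$ of degree $O(1/r)$ maps this annulus into the domain of $\Phi_{g_i}$, so the period of $w_i$ is at least a constant times $r$. After decreasing $\kappa$, the map $w_i$ is therefore injective on $\D(0,\kappa r)$. The area of the image tends to $0$ with $r$, uniformly in $v_i$. Hence $w_i(\D(0,\kappa r/2))\subset\D(v_i,\rho/2)$ for small $r$.

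By Fact \ref{fact:rays}, finitely many points cut the interval $|\theta|<\kappa r/2$ into pieces, on each of which $w_i(\ii\theta)=\psi_i(\lambda_ir+\ii(c_i+\lambda_i\theta))$ for some $c\in\T^S$ and all $i$. By \eqref{eq:tail} and the injectivity of $w_i$, the set of $\theta$ for which one of the tails below these points has length at least $\rho/2$ has measure $o(r)$. For almost every other $\theta$, the identity $H\circ w=0$ continues analytically along the tails to the landing points.
\end{proof}

\subsection{Inverse branches}
Let $(f,a)$ be an active pair of degree $d$ over $X$, and let $\overline X$ be the smooth completion of $X$. The function $G_{f_t}(w)$ is continuous and plurisubharmonic in $(t,w)$, and pluriharmonic where it is positive. Non-negative harmonic functions on $X$ are constant, so the measure $\mu=dd^cG$ is not zero. It is carried by $\partial\Omega\subset X$ and has a continuous potential, so $X\setminus\Omega$ is not polar.

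Put $\xi_k(t)=f_t^k(a(t))$. This is a rational function on $\overline X$ of degree $O(d^k)$, and $G_{f_t}(\xi_k(t))=d^kG(t)$.

\begin{definition}
We say that $k$ is \emph{$\rho$-good for $t$} if $\xi_k$ is injective on the component of $\xi_k^{-1}(\D(\xi_k(t),\rho))\subset\overline X$ that contains $t$. The inverse map, defined on $\D(\xi_k(t),\rho)$, is the \emph{associated branch}.
\end{definition}

\begin{lemma}\label{lem:good}
For every compact $K\subset X$,
\[
\lim_{\rho\to0}\ \limsup_{k\to\infty}\ \mu\{t\in K: k\text{ is not $\rho$-good for }t\}=0.
\]
\end{lemma}

\begin{proof}
We may assume that $K$ lies in a coordinate disk. Cover $K$ by disks $D'_l$ and $\C$ by disks $D_j$, all of radius $\rho$, so that the doubled disks have bounded overlap. Let $W_j$ be the union of the components of $\xi_k^{-1}(2D_j)$ on which $\xi_k$ is not injective. By the Riemann--Hurwitz formula, $\xi_k$ has $O(d^k)$ critical points, and a component of degree $e\ge2$ contains at least $e/2$ of them. So the degrees of the maps $W_j\to2D_j$ add up to $O(d^k)$.

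Keep only the pairs $(l,j)$ for which $D'_l\times D_j$ meets $\{G_{f_t}(w)=0\}$. On $2D'_l\times2D_j$ we then have $G_{f_t}(w)\le\eps(\rho)$, where $\eps(\rho)\to0$ with $\rho$. Take a cutoff function supported in this bidisk, equal to $1$ on $D'_l\times D_j$, with second derivatives $O(\rho^{-2})$. Evaluating it at $(t,\xi_k(t))$ and restricting to $W_j$ gives a test function $\chi_{lj}$. We have $\sum\chi_{lj}\ge1$ at each point of $K\cap\partial\Omega$ for which $k$ is not $\rho$-good, and
\[
\sum_{l,j}\int\chi_{lj}\,d\mu=\sum_{l,j}\int G\,dd^c\chi_{lj}\lesssim\frac{\eps(\rho)}{d^k\rho^2}\sum_{l,j}\int_{W_j\cap2D'_l}(1+|\xi_k'|^2)\,dA\lesssim\eps(\rho)\Bigl(\frac1{d^k\rho^2}+1\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rescale}
Let $(f_i,a_i)$, $i\in S$, be active pairs, and let $t^l\to t^*$ in $\prod\partial\Omega_i$. Let $F$ be holomorphic near $t^*$, with $F(t^l)=0$ and with all first partial derivatives non-zero at $t^*$. Suppose that $k_{i,l}\to\infty$ is $\rho$-good for $t_i^l$, with associated branch $\sigma_{i,l}$. Along a subsequence, the centers $\xi_{i,k_{i,l}}(t_i^l)$ converge to points $w_i^*$, and there are $\eps_l>0$ such that
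\[
\eps_l^{-1}F\bigl((\sigma_{i,l}(w_i))_{i\in S}\bigr)\longrightarrow\sum_{i\in S}H_i(w_i)
\]
locally uniformly on $\prod\D(w_i^*,\rho)$. Each $H_i$ is univalent or zero, and at least one is univalent.
\end{lemma}

\begin{proof}
The centers lie in filled Julia sets, so they are bounded. Since $\xi_{i,k}\to\infty$ locally uniformly on $\Omega_i$, the maps $\sigma_{i,l}$ eventually omit any compact subset of $\Omega_i$. They therefore form a normal family. A limit omits $\Omega_i$ and takes the value $t_i^*\in\partial\Omega_i$, so it is constant.

Work in local coordinates at $t^*$, and let $\eps_l\to0$ be the largest of the numbers $|\sigma'_{i,l}|$ at the centers. By Koebe's theorem, we may assume that $(\sigma_{i,l}-t_i^l)/\eps_l$ converges. Each limit is univalent or zero, and not all are zero. Now expand $F$ to first order at $t^l$.
\end{proof}

For the constant pair $f_t=g$, $a(t)=t$, we have $\xi_k=g^k$ and $\mu=\mu_g$. In this case the branches respect small changes of angle.

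\begin{lemma}\label{lem:coherent}
Let $\eps>0$. For every small $\rho>0$ there is $\delta>0$ such that, for all large $k$ and all $|\tau|\le\delta$, the following holds for $\theta\in\T$ outside a set of measure $\eps$. The integer $k$ is $\rho$-good for $\gamma_g(\theta)$, the point $\gamma_g(d^k\theta+\tau)$ is within $\rho/2$ of $\gamma_g(d^k\theta)$, and the associated branch sends it to $\gamma_g(\theta+d^{-k}\tau)$.
\end{lemma}

\begin{proof}
The first condition comes from Lemma \ref{lem:good}. Choose $r$ such that $\ell_g(r,\cdot)<\rho/8$ outside a set of small measure. The line $\re u=rd^{-k}$ meets $O(d^k/r)$ slits per period. So if $\delta$ is small, then for most $\theta$ the segment of this line between heights $\theta$ and $\theta+d^{-k}\tau$ meets no slit, and its image under $g^k\circ\psi_g$ has length less than $\rho/8$. The image of the segment under $\psi_g$ and the two adjacent tails form a path from $\gamma_g(\theta)$ to $\gamma_g(\theta+d^{-k}\tau)$. For most $\theta$ the image of this path under $g^k$ has length less than $\rho/2$, so the path lies in the image of the associated branch.
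\end{proof}

\section{Analytic relations between landing points}\label{sec:landing}

The main result of this section is Proposition \ref{prop:landing}. We use the following part of the theorem of Medvedev and Scanlon \cite{MS}; see also \cite[Section 1.2]{Xie}.

\begin{fact}\label{fact:MS}
Let $g_1,\dots,g_N$ be non-exceptional polynomials, $N\ge2$. Every proper irreducible subvariety of $\C^N$ that is periodic under $(g_1,\dots,g_N)$ has a non-dominant projection to some two coordinates.
\end{fact}

\begin{lemma}\label{lem:two}
Let $g_1,g_2$ be monic non-exceptional polynomials of the same degree $d$. Let $a,b\ge1$ be integers, let $c\in\T$, and let $\sigma$ be holomorphic on a disk $U$. Suppose that
\[
\gamma_2(b\theta+c)=\sigma(\gamma_1(a\theta))
\]
for $\theta$ in a set $E\subset\T$ of positive measure. Then $g_1$ and $g_2$ are intertwined, and the sequence $(d^kc)$ is not dense in $\T$.
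\end{lemma}

\begin{proof}
After shrinking $U$ and $E$, we may assume that $\sigma$ is bounded and that $\gamma_1(a\theta)\in\frac12U$ for $\theta\in E$. Let $|E|$ denote normalized measure. Put $\Gamma_c(\theta)=(\gamma_1(a\theta),\gamma_2(b\theta+c))$, and let $\nu_c$ be the law of $\Gamma_c$. Then $(g_1,g_2)\circ\Gamma_c(\theta)=\Gamma_{dc}(d\theta)$.

Fix a large integer $L$. For each $k$, a set of $\alpha\in\T$ of positive measure has at least $|E|d^k$ preimages in $E$ under multiplication by $d^k$. Choose $L^2$ such angles $\alpha_j$, for which the points $\gamma_1(a\alpha_j)$ are distinct and are not critical values of $g_1^k$. Let $P_k$ be a polynomial of norm $1$ and bidegree at most $(L,L)$ that vanishes at all the points $\Gamma_{d^kc}(\alpha_j)$. The function
\[
Q_k(w)=P_k\bigl(g_1^k(w),g_2^k(\sigma(w))\bigr)
\]
satisfies $\log|Q_k|\le O(Ld^k)$ on $U$. It vanishes at $\gamma_1(a\theta)$ whenever $\theta\in E$ and $d^k\theta=\alpha_j$. Distinct preimages of a ray cannot land together at a point where $g_1^k$ is locally injective. So $Q_k$ has at least $L^2|E|d^k/a$ zeros in $\frac12U$. On $\frac12U$ each corresponding Blaschke factor has modulus at most $4/5$. If $L$ is large enough, it follows that $Q_k\to0$ uniformly on $\frac12U$.

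Let $\mathcal C$ be the set of limit points of $(d^kc)$. Given $c'\in\mathcal C$, pass to a subsequence with $d^kc\to c'$ and $P_k\to P\ne0$. Translation is continuous in $L^1(\T)$ and multiplication by $d$ is mixing, so
\[
|E|\int|P|\,d\nu_{c'}=\lim\int_E\bigl|P_k(\Gamma_{d^kc}(d^k\theta))\bigr|\,\frac{d\theta}{2\pi}=0.
\]
Thus each $\nu_{c'}$ is carried by a curve of bidegree at most $(L,L)$.

Put $N=(L+1)^2$, and let $Z\subset(\C^2)^N$ be the Zariski closure of $\bigcup_{c'\in\mathcal C}(\operatorname{supp}\nu_{c'})^N$. It is a proper subvariety, because $N$ general points lie on no such curve. Since $d\mathcal C=\mathcal C$, the product of $N$ copies of $(g_1,g_2)$ maps $Z$ onto itself and permutes its components. By Fact \ref{fact:MS}, each component projects onto a periodic curve or point in some two coordinates. The measure $\nu_{c'}^{\otimes N}$ charges one of the components. A product of two non-atomic measures charges no curve, so the two coordinates belong to the same factor $\C^2$.

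Hence there is a finite union $Z'$ of $(g_1,g_2)$-periodic curves with $\nu_{c'}(Z')>0$ for all $c'\in\mathcal C$. Horizontal and vertical lines are $\nu_{c'}$-null, so $g_1$ and $g_2$ are intertwined. If $\mathcal C=\T$, integrating over $c'$ gives $(\mu_{g_1}\otimes\mu_{g_2})(Z')>0$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:notanalytic}
If $g$ is non-exceptional, then $\gamma_g$ does not agree with a real-analytic function on any set of positive measure.
\end{corollary}

\begin{proof}
Suppose that $\gamma_g=q$ on $E$. Since $\mu_g$ has no atoms, $q$ is univalent near some density point of $E$. For all small $c$ we have $\gamma_g(\theta+c)=q(q^{-1}(\gamma_g(\theta))+c)$ on a set of positive measure. Almost every $c$ has a dense orbit, which contradicts Lemma \ref{lem:two}.
\end{proof}

\begin{proposition}\label{prop:landing}
Let $g_0(w)=w^2$, and let $g_1,\dots,g_n$ be monic, non-exceptional and pairwise non-intertwined. Let $S\subset\{0,\dots,n\}$, $\lambda\in\R_{>0}^S$ and $c\in\T^S$. For every local hypersurface $W\subset\C^S$, the set of $\theta\in\R$ with $\gamma(c+\lambda\theta)\in W$ has measure zero.
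\end{proposition}

\begin{proof}
Passing to iterates does not change the $\gamma_i$. So we may assume that any two of the degrees $d_i$ are equal or multiplicatively independent.

Suppose that the statement fails, and take $S$ minimal among all failures, for all $\lambda$ and $c$. Then $|S|\ge2$. Replace $W$ by a connected locally closed complex submanifold of least dimension that contains $\gamma(c+\lambda\theta)$ for a set of $\theta$ of positive measure. Proper analytic subsets of $W$ are then negligible. By the minimality of $S$, every projection of $W$ that omits one coordinate has rank $|S|-1$. After shrinking, $W=\{F=0\}$, where no first partial derivative of $F$ vanishes. Fix a bounded set $E$ of positive measure that is sent into a compact subset of $W$.

We first choose the scales at which we zoom in.

\begin{claim}\label{claim:scales}
There are $R_l\to\infty$ and integers $k_{i,l}$ such that $\lambda_i^l:=\lambda_id_i^{k_{i,l}}/R_l$ has a limit $\lambda_i'>0$, and such that the closure $T$ of $\R\lambda'$ in $\T^S$ is a product of subtori, one for each block of coordinates of equal degree.
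\end{claim}

\begin{proof}
Let $d$ run over the distinct degrees. The closure of the diagonal line in $\prod_d\R/\Z\log d$ is a subtorus, with Lie algebra $\mathfrak l$. Each $x\in\mathfrak l$ is a limit of vectors $(k_d\log d-\log R)_d$ with $R\to\infty$. The subtorus maps onto the product of any two factors, so the functions $e^{x_d}$ are linearly independent on $\mathfrak l$. Hence, for almost every $x$, any relation $\sum m_i\lambda_ie^{x_{d_i}}=0$ with $m_i\in\Z$ holds for each degree separately. Take $\lambda_i'=\lambda_ie^{x_{d_i}}$.
\end{proof}

Call $b\in\T^S$ \emph{tame} if, for each $i$, the ray of angle $b_i$ lands, the orbit of its landing point contains no critical point of $g_i$, and $\gamma_i$ is approximately continuous at $b_i$. This excludes a null set of values of each coordinate. A \emph{system} at a tame point $b$ is a tuple of univalent germs $H_i$ at the points $\gamma_i(b_i)$ such that
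\begin{equation}\label{eq:system}
\sum_{i\in S}H_i\bigl(\gamma_i(b_i+\lambda_i'\tau)\bigr)=0
\end{equation}
for a set of $\tau$ of density one at $0$. This is a Borel condition on $b$ and the Taylor coefficients of the $H_i$. So the sets and functions defined from it below are Souslin, and therefore measurable.

\begin{claim}\label{claim:systems}
In some coset of $T$, the set $\mathcal B$ of points that carry a system has positive Haar measure.
\end{claim}

\begin{proof}
Put $c^l(\theta)=(d_i^{k_{i,l}}(c_i+\lambda_i\theta))_i$, so that $c^l(\theta+\tau/R_l)=c^l(\theta)+\lambda^l\tau$. By Lemma \ref{lem:coherent} and Fubini's theorem, there are $\rho,\delta>0$ and, for large $l$, sets $E_l\subset E$ of measure at least $|E|/2$ with the following property. If $\theta\in E_l$, then each $k_{i,l}$ is $\rho$-good for $\gamma_i(c_i+\lambda_i\theta)$, and for at least half of all $\tau\in[0,\delta]$:
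\begin{itemize}
\item $\theta+\tau/R_l\in E$;
\item each coordinate of $\gamma(c^l(\theta)+\lambda^l\tau)$ is within $\rho/2$ of that of $\gamma(c^l(\theta))$, and the associated branches send this point to $\gamma(c+\lambda(\theta+\tau/R_l))$.
\end{itemize}
Let $\mathcal C$ be the closed set of limit points of sequences $c^l(\theta_l)$ with $\theta_l\in E_l$. Push forward by $c^l$ the Lebesgue measure on a bounded interval containing $E$. Any weak limit is invariant under $T$ and charges $\mathcal C$. So $\mathcal C$ has positive Haar measure in some coset of $T$.

Let $b\in\mathcal C$. Along a suitable sequence, $\gamma(c^l(\theta_l)+\lambda^l\tau)\to\gamma(b+\lambda'\tau)$ in $L^1[0,\delta]$, and hence almost everywhere along a subsequence. Lemma \ref{lem:rescale} now gives \eqref{eq:system} on a set of $\tau$ of measure at least $\delta/2$, with each $H_i$ univalent or zero and not all zero. By the minimality of $S$, none is zero. For almost every $\tau$ in this set, the $H_i$ form a system at $b+\lambda'\tau$. Fubini's theorem gives the claim.
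\end{proof}

\textbf{Case 1.} $|S|=2$. If $0\in S$, then $\gamma_0(\theta)=e^{\ii\theta}$, and the relation $F=0$ contradicts Corollary \ref{cor:notanalytic}. So let $S=\{1,2\}$. If $T\ne\T^2$, then $d_1=d_2$ and $\lambda_1'/\lambda_2'$ is rational. In that case \eqref{eq:system} and Lemma \ref{lem:two} show that $g_1,g_2$ are intertwined. If $T=\T^2$, then $\mathcal B$ contains points $(b_1,b_2)$ and $(b_1,b_2')$ such that $b_2'-b_2$ has a dense orbit under multiplication by $d_2$. Eliminating $\gamma_1$ between their systems contradicts Lemma \ref{lem:two} for the pair $(g_2,g_2)$.

\textbf{Case 2.} $|S|\ge3$. Let $(H_i)$ and $(\widetilde H_i)$ be two systems at the same point. The germs $\sum H_i=0$ and $\sum\widetilde H_i=0$ coincide, since otherwise eliminating one variable would contradict the minimality of $S$. On this hypersurface $\widetilde H_i'(w_i)/H_i'(w_i)$ does not depend on $i$. Any two coordinates are independent on it, so this ratio is constant. Thus $H_i$ is unique up to composition with an affine map.

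Fix $j\in S\setminus\{0\}$. For suitable $\rho,r>0$, a subset $\mathcal B'\subset\mathcal B$ of positive measure consists of points $b$ at which $H_j$ is univalent on $\D(\gamma_j(b_j),2\rho)$ and $\ell_{g_j}(r,b_j)<\rho$. By uniqueness, the number
\[
\eta(b)=\frac{(H_j\circ\psi_j)''}{(H_j\circ\psi_j)'}(r+\ii b_j)
\]
depends only on $b\in\mathcal B'$.

Let $T_0$ be the group of $e\in T$ with $d_i^ke_i=0$ for some $k$ and all $i$. It is dense in $T$ by Claim \ref{claim:scales}. Suppose that $b,b+e\in\mathcal B'$ with $e\in T_0$. There is a germ $\delta_i$ with $g_i^k\circ\delta_i=g_i^k$ that sends $\gamma_i(b_i)$ to $\gamma_i(b_i+e_i)$. It sends $\psi_i(x+\ii b_i)$ to $\psi_i(x+\ii(b_i+e_i))$ for small $x$. By approximate continuity, it sends $\gamma_i(b_i+\tau)$ to $\gamma_i(b_i+e_i+\tau)$ for a set of $\tau$ of density one at $0$. So if $(\widetilde H_i)$ is a system at $b+e$, then $(\widetilde H_i\circ\delta_i)$ is a system at $b$. Hence $\widetilde H_j(\psi_j(x+\ii(b_j+e_j)))$ is an affine function of $H_j(\psi_j(x+\ii b_j))$ for small $x$, and by analytic continuation for all $x\le r$. Therefore $\eta(b+e)=\eta(b)$. Since $T_0$ acts ergodically, $\eta$ is almost everywhere equal to a constant $\eta_0$.

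Fix a typical $b\in\mathcal B'$ and a system $(H_i)$ at $b$. For a set of $\tau$ of density one at $0$, the point $b+\lambda'\tau$ lies in $\mathcal B'$, has $\eta=\eta_0$, and carries the same system, and its $j$-th tail lies in the disk on which $H_j$ is univalent. By the identity theorem, $(H_j\circ\psi_j)''=\eta_0(H_j\circ\psi_j)'$ near $r+\ii b_j$. So $H_j\circ\psi_j$ agrees there with an entire function. Continuing along these tails, we find that $H_j\circ\gamma_j$ agrees with an entire function of the angle on a set of positive measure. This contradicts Corollary \ref{cor:notanalytic}.
\end{proof}

\section{Reduction to a foliation by curves}\label{sec:reduction}

Until the end of Section \ref{sec:main}, we assume that Theorem \ref{thm:main} is false and that $n\ge1$ is the least integer for which it fails. From now on $t_i,z_i$ are the coordinates on $\prod(X_i\times\C^*)$, and we write $G_i$ for $G_i\circ t_i$. For $J\subset[n]$, let $\pi_J$ be the projection to the factors indexed by $J$.

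Given an irreducible subvariety $V$, fix a countable algebraically closed field $\Bbbk$ over which $V$ and the pairs are defined. A point of $V$ is \emph{generic} if it lies on no proper subvariety defined over $\Bbbk$. Any two generic points are conjugate under $\operatorname{Aut}(\C/\Bbbk)$. So two of the polynomials $f_{i,t_i}$ are intertwined either at all generic points or at none.

In a counterexample of rank $m$, choose a generic point near which the image is an $m$-dimensional manifold on which no $dt_i$ vanishes. Cut by $m-1$ general hyperplanes through this point, and replace $V$ by the Zariski closure of the resulting germ of a curve, enlarging $\Bbbk$ accordingly. Generic points of the new variety are generic in the old one. We may therefore assume the following.
\begin{itemize}
\item[(V1)] We have $\dim V\le n$, and $V$ is the Zariski closure of a germ of a curve on which each $t_i$ is non-constant and $|z_i|=e^{-G_i}$.
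\item[(V2)] At generic points of $V$, the $f_{i,t_i}$ are non-exceptional and pairwise non-intertwined.
\item[(V3)] If $\emptyset\ne J\subsetneq[n]$, then $\dim\pi_J(V)\ge|J|+1$.
\end{itemize}
The last property follows from the minimality of $n$.

The \emph{type} of $y\in V$ is $I(y)=\{i:G_i(y)=0\}$, and $V^\circ$ is the open set of points of empty type. Where $G_j>0$, put $\zeta_j=z_j/\phi_j(t_j)$, with $\phi_j$ a local B\"ottcher function. This is well defined up to a constant factor. If $J\cap I(y)=\emptyset$, let $V_J(y)$ be the germ at $y$ of the subset of $V$ on which $\zeta_J=(\zeta_j)_{j\in J}$ equals $\zeta_J(y)$.

\begin{lemma}\label{lem:fibers}
Let $y\in V$ be generic, let $I\supset I(y)$ be non-empty, and put $J=[n]\setminus I$. Then
\begin{enumerate}
\item $\dim V_J(y)\le|I|$;
\item $y$ is an isolated point of its fiber under $\pi_I|_{V_J(y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
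Let $W\subset V_J(y)$ be an irreducible germ at $y$, with Zariski closure $\overline W$. Let $J'$ be the set of $j\in J$ for which $t_j$ is non-constant on $W$. For the other $j\in J$, both $t_j$ and $z_j$ are constant on $W$. Very general points of $W$ are generic in $V$, and $|J'|<n$. So Theorem \ref{thm:main} applies to $\pi_{J'}|_W$, after the $z_j$ are multiplied by constants. Adding the dimension of the general fiber of $\pi_{J'}|_W$, we get
\[
\dim\overline W\ge|J'|+\dim W.
\]
Now $\overline W$ lies in the fiber of $\pi_{J\setminus J'}|_V$ through the generic point $y$, which has dimension at most $n-|J\setminus J'|$ by (V1) and (V3). This gives (1).

If $\dim W\ge1$ and $\pi_I$ is constant on $W$, then $J'\ne\emptyset$, and $\overline W$ lies in the fiber of $\pi_{[n]\setminus J'}|_V$ through $y$. By (V3) this fiber has dimension at most $|J'|-1$. This contradiction gives (2).
\end{proof}

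\begin{construction}\label{cons:box}
Let $y$ be generic of type $I\ne\emptyset$, and put $J=[n]\setminus I$. By Lemma \ref{lem:fibers}(2), there is a coordinate polydisk $N''$ about $\pi_J(y)$, with $\zeta_J$ defined near $\overline{N''}$, such that $y$ is the only point of $V\cap(\{\pi_I(y)\}\times\overline{N''})$ with $\zeta_J=\zeta_J(y)$. By compactness, there are coordinate polydisks $N'\Subset\widetilde N'$ about $\pi_I(y)$ such that $\zeta_J$ is bounded away from $\zeta_J(y)$ on $V\cap(\widetilde N'\times\partial N'')$. We call $N'\times N''$ a \emph{box at $y$}. A path in $V$ that starts close to $y$, and along which $\zeta_J$ is constant, can leave the box only through $\partial N'\times N''$.
\end{construction}

When the $\Omega_i$ are not simply connected, the continuation of the curve in (V1) need not be closed in $V^\circ$. We therefore consider all such curves together. The set $\{y\in V^\circ:\dim V_{[n]}(y)\ge1\}$ is a closed analytic subset of $V^\circ$, by the semicontinuity of fiber dimension. Let $Y$ be an irreducible component that contains the curve in (V1). Very general points of $Y$ are generic in $V$. At such a point $V_{[n]}(y)$ has dimension one, by Lemma \ref{lem:fibers}(1) with $|I|=1$, and it lies in $Y$.

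Hence $\zeta=\zeta_{[n]}$ has rank $\dim Y-1$ on $Y$. Let $Y^*$ be the set of smooth points of $Y$ where this rank is attained. The complement $Y\setminus Y^*$ is analytic, and the fibers of $\zeta$ foliate $Y^*$ by Riemann surfaces. We consider only leaves that contain a generic point. On such a leaf $|z_i|e^{G_i}$ is constant, and each $t_i$ is non-constant by Lemma \ref{lem:fibers}(2).

Embed $V$ in an affine space, and give the leaves the metric induced by the Euclidean K\"ahler form $\omega$. The local determinations of $\log\zeta$ differ by translations. So, with $\beta=\sum_j\ii\,d\log\zeta_j\wedge\overline{d\log\zeta_j}$, the form $\beta^{\dim Y-1}$ is a transverse volume that is invariant under holonomy. The measure
\[
dv=\omega\wedge\beta^{\dim Y-1}
\]
on $Y^*$ is locally the product of leafwise area and this transverse volume. It is finite on compact subsets of $V^\circ$, because the analytic set $Y$ has locally finite volume.

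\section{Brownian motion on the leaves}\label{sec:BM}

The goal of this section is Proposition \ref{prop:harnack}. We begin with a single active pair $(f,a)$. Fix a smooth conformal metric on $\overline X$. Brownian motion on $\overline X$ avoids the punctures and leaves $\Omega$ in finite time. Let $\mathfrak g$ be the Green function of the motion killed at that time, and let $\mathcal E(t)=\int\mathfrak g(t,\cdot)\,dA$ be its expected lifetime.

\begin{lemma}\label{lem:onepair}
Start the motion at $o\in\Omega$. There is a constant $c_o$ such that:
\begin{enumerate}
\item $\mathfrak g(o,\cdot)\le c_oG$ outside a neighborhood of $o$, and the law of the exit point is at most $c_o\mu$;
\item almost surely $\mathcal E/G$ is bounded along the path.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality is the maximum principle. Extend $\mathfrak g(o,\cdot)$ by zero. Away from $o$, the function $c_oG-\mathfrak g(o,\cdot)$ is continuous, non-negative, harmonic on $\Omega$ and zero elsewhere. So it is subharmonic, which gives the second inequality after adjusting $c_o$.

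Let $K$ be a compact subset of $\{\mathcal E>M\mathfrak g(o,\cdot)\}$, with equilibrium measure $\nu$. The potential of $\nu$ is at most $1$, so
\[
\PP_o(\text{the path meets }K)=\int\mathfrak g(o,\cdot)\,d\nu\le\frac1M\int\mathcal E\,d\nu\le\frac{\Area(\overline X)}M.
\]
Letting $M\to\infty$ and using (1) gives (2).
\end{proof}

Now let $C$ be a leaf, and let $(B_s)$ be Brownian motion on $C$, run for its whole lifetime.

\begin{lemma}\label{lem:limit}
From any starting point, the following hold almost surely.
\begin{enumerate}
\item The path converges to a point $p\in V$.
\item Fix an open set $N\subset V$, a component $C_0$ of $C\cap N$ in the leaf topology, and a closed analytic subset $W\subset N$ that does not contain $C_0$. If the path eventually stays in $C_0$, then $p\notin W$.
\item The point $p$ is generic, and $I(p)\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path $t_i(B)$ is a time change of part of a Brownian path on $\overline X_i$ before its exit from $\Omega_i$. So it converges in $X_i$. The martingale $z_i(B)$ is bounded, and its limit is non-zero because $G_i(B)$ converges. This proves (1).

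For (2), cover $N$ by countably many open sets in which $W$ is defined by finitely many equations. The set $C_0\cap W$ is countable, so the path avoids it at all positive rational times. If the path stays in one of the open sets after such a time, then one of the equations, evaluated along the path, is a convergent time-changed planar Brownian motion started away from $0$. Its limit is not $0$.

By (2), the point $p$ is generic and is not in $Y\setminus Y^*$. It is not in $Y^*$ either, since the path would then converge inside $C$. As $Y$ is closed in $V^\circ$, we get (3).
\end{proof}

For each $I$, the function $x\mapsto\PP_x(I(p)=I)$ is harmonic on $C$, so it is positive everywhere or nowhere. Choose $I$ minimal under inclusion such that it is positive. We call $I$ a \emph{minimal type} of $C$.

\begin{lemma}\label{lem:types}
If $y$ is a generic point in the closure of $C$ in $V$ and $I(y)\subsetneq I$, then $I(y)=\emptyset$.
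\end{lemma}

\begin{proof}
Suppose that $I(y)\ne\emptyset$, take a box $N'\times N''$ at $y$, and let $x\in C$ tend to $y$. Let $i\in I(y)$. The point $t_i(y)$ is a regular boundary point of $\Omega_i$, because $G_i$ is a barrier. So, with probability tending to $1$, the whole path $t_i(B)$ stays near $t_i(y)$. Since $|z_i|$ is a constant times $e^{-G_i}$, we also have, for all stopping times $s$,
\begin{equation}\label{eq:zvar}
\EE_x|z_i(B_s)-z_i(x)|^2=\EE_x|z_i(B_s)|^2-|z_i(x)|^2=O(G_i(x)).
\end{equation}
So with positive probability $\pi_{I(y)}(B)$ never leaves $N'$. The path then never leaves the box, and $I(p)\subset I(y)$. This contradicts the minimality of $I$.
\end{proof}

We compare the $G_i$ with the following substitutes for the Green function of $C$. Choose smooth functions $\varphi_m\ge0$ with compact support in $V^\circ$ that increase to $\infty$. On every leaf put
\[
U\varphi(x)=\EE_x\int\varphi(B_s)\,ds,\qquad e_m(x)=1-\EE_x\exp\Bigl(-\int\varphi_m(B_s)\,ds\Bigr).
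\]
By Lemma \ref{lem:limit}(3), the path spends a finite time in the support of $\varphi_m$. So $0\le e_m<1$ and $e_m\uparrow1$. The Markov property gives
\begin{equation}\label{eq:FK}
e_m=U\varphi_m',\qquad\text{where }\varphi_m'=\varphi_m(1-e_m).
\end{equation}
In particular, $e_m$ is smooth and superharmonic on leaves. Since $G_i$ is positive, harmonic, and bounded below on the support of $\varphi_m$,
\begin{equation}\label{eq:upper}
e_m\le c_mG_i\qquad\text{for all }i
\end{equation}
with some constant $c_m$. In the other direction, $|B_s-x|^2-2s$ is a local martingale. So, with probability at least $1/2$, the path needs time $\delta^2/4$ to leave a ball of radius $\delta$ about $x$ in $V^\circ$. Consequently, for each compact $K\subset V^\circ$ and all large $m$,
\begin{equation}\label{eq:lower}
\PP_x(\text{the path meets }K)\le4e_m(x)\qquad\text{for all }x\in C.
\end{equation}

The next lemma is the key step.

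\begin{lemma}\label{lem:key}
Let $I$ be a minimal type of $C$, and put $G_I=\sum_{i\in I}G_i$. Almost surely on the event $I(p)=I$, the ratio $G_I/e_m$ is bounded along the path for all large $m$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:onepair} and \ref{lem:limit}, it suffices to consider a path whose limit $p$ is generic of type $I$, and along which $\mathcal E_i(t_i)/G_i$ is bounded for each $i$. Fix such a path, and suppose that the conclusion fails. Then there are points $x_m\to p$ on it with $e_m(x_m)=o(G_I(x_m))$.

Take a box $N'\times N''$ at $p$ and put $J=[n]\setminus I$. For large $m$ we have $\zeta_J(x_m)=\zeta_J(p)$. Start a new Brownian motion at $x_m$. Let $y_m$ be the point where it leaves the box, or its limit if it never does. In the first case $\pi_I(y_m)\in\partial N'$. In the second case $I(y_m)=I$ almost surely, by minimality, so $G_I(y_m)=0$. In the coordinates of $N'$, the variance of $t_i(y_m)$ is $O(\mathcal E_i(t_i(x_m)))$ for $i\in I$. Together with \eqref{eq:zvar}, this gives
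\begin{equation}\label{eq:var}
\EE|\pi_I(y_m)-\pi_I(x_m)|^2=O(G_I(x_m)).
\end{equation}

Let $\nu_m$ be the law of $y_m$, restricted to the first case and divided by $G_I(x_m)$. These measures have bounded mass by \eqref{eq:var}, and $\int G_I\,d\nu_m=1$ because $G_I$ is harmonic. Let $\nu$ be a weak limit. Then $\int G_I\,d\nu=1$, while $\nu(V^\circ)=0$ by \eqref{eq:lower}. So $\nu$ charges the set of points $y$ in the closure of $C$ with $\emptyset\ne I(y)\subsetneq I$. By Lemma \ref{lem:types}, these points are not generic. Hence $\nu$ charges a proper subvariety $Z\subset V$ defined over $\Bbbk$. Note that $p\notin Z$.

The measure $\nu$ is carried by the set $W=\{\zeta_J=\zeta_J(p)\}\subset V\cap(\widetilde N'\times N'')$. The projection $W\to\widetilde N'$ is proper, and $p$ is alone in its fiber. So $\pi_I(W\cap Z)$ is an analytic subset of $\widetilde N'$ that misses $\pi_I(p)$. Choose a holomorphic function $Q$ on $\widetilde N'$ that vanishes on this subset and equals $1$ at $\pi_I(p)$. The random variable $Q_m=Q(\pi_I(y_m))/Q(\pi_I(x_m))$ satisfies $\EE Q_m=1$ and $\EE\log|Q_m|\ge0$. Consider the non-negative function $\Xi(q)=\frac12(|q|^2-1)-\log|q|$. By \eqref{eq:var},
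\[
\EE\,\Xi(Q_m)\le\tfrac12\EE|Q_m-1|^2=O(G_I(x_m)).
\]
By lower semicontinuity, $\int\Xi(Q\circ\pi_I)\,d\nu<\infty$. Since $\Xi(0)=\infty$, we get $\nu(Z)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:harnack}
There are a leaf $C$, a starting point $o\in C$ and a non-empty set $I$ with the following properties. The event $I(p)=I$ has positive probability. Almost surely on this event, for all $i,j\in I$, the ratio $G_i/G_j$ is bounded along the path and
\[
\int\bigl|\nabla\log(G_i/G_j)\bigr|^2(B_s)\,ds<\infty.
\]
\end{proposition}

\begin{proof}
The Green function of each leaf is symmetric, and the transverse measure is invariant under holonomy. So leafwise Brownian motion is symmetric with respect to $v$ (compare \cite{Gar}): for non-negative Borel functions,
\begin{equation}\label{eq:sym}
\int\varphi\,U\chi\,dv=\int\chi\,U\varphi\,dv.
\end{equation}
Fix $i$ and $m$, and put $F=e_mG_i/(e_m+G_i)$. A direct computation, using $\Delta G_i=0$ and $\Delta e_m\le0$, gives
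\[
-\tfrac12\Delta F\ \ge\ \frac{|G_i\nabla e_m-e_m\nabla G_i|^2}{(e_m+G_i)^3}=e_m\chi,\qquad\text{where }\chi=\frac{e_mG_i^2}{(e_m+G_i)^3}\,\bigl|\nabla\log(G_i/e_m)\bigr|^2.
\]
Here we put $\chi=0$ on leaves where $e_m\equiv0$. By It\^o's formula, $U(e_m\chi)\le F\le e_m$. Using \eqref{eq:FK} and \eqref{eq:sym}, we get for every $l$
\[
\int e_le_m\chi\,dv=\int\varphi_l'\,U(e_m\chi)\,dv\le\int\varphi_l'e_m\,dv=\int e_l\varphi_m'\,dv\le\int\varphi_m\,dv<\infty.
\]
Letting $l\to\infty$ gives $\int\varphi_m'\,U\chi\,dv=\int e_m\chi\,dv<\infty$. So $U\chi$ is finite almost everywhere on $\{\varphi_m>0\}$.

Choose a generic point $o\in Y^*$ at which $U\chi$ is finite for all $i$ and all large $m$. Let $C$ be its leaf and $I$ a minimal type. By \eqref{eq:upper} and Lemma \ref{lem:key}, on the event $I(p)=I$ the ratios $G_i/e_m$ with $i\in I$ are bounded above and below along the path, for large $m$. So the finiteness of $\int\chi(B_s)\,ds$ gives that of $\int|\nabla\log(G_i/e_m)|^2(B_s)\,ds$. The proposition follows.
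\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Take $C$, $o$ and $I$ as in Proposition \ref{prop:harnack}, and assume that $1\in I$. We add the constant pair $(w^2,t)$ over $X_0=\C$. Let $t_0$ be the positive multiple of $1/z_1$ for which $G_0=\log|t_0|$ equals $G_1$ on $C$, and put $I_0=I\cup\{0\}$.

\begin{claim}\label{claim:relation}
Almost surely on the event $I(p)=I$, there are a non-empty set $S\subset I_0$ and a holomorphic function $F$ of $(t_i)_{i\in S}$ near $(t_i(p))_{i\in S}$, with all first partial derivatives non-zero, that vanishes along the end of the path.
\end{claim}

\begin{proof}
Let $N$ run over a countable basis of $V$, and $C_0$ over the components of $C\cap N$. Let $W$ be the smallest closed analytic subset of $N$ containing $C_0$; it is irreducible. Suppose that $p\in N$ and that the path eventually stays in $C_0$. By Lemma \ref{lem:limit}(2), almost surely $p$ is a smooth point of $W$ at which every subfamily of the $t_i$ has its generic rank. If $N$ is small, the germ of $W$ lies in $V_{[n]\setminus I}(p)$, so $\dim W<|I_0|$ by Lemma \ref{lem:fibers}(1). Take $S\subset I_0$ minimal such that the $dt_i$, $i\in S$, are linearly dependent on $W$. The constant rank theorem gives $F$.
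\end{proof}

Choose an event $A\subset\{I(p)=I\}$ of positive probability, and a constant $M$, such that on $A$ the path stays in a fixed compact subset of $V$ and $M^{-1}\le G_i/G_1\le M$ for $i\in I_0$. Let $s(x)$ be the first time at which $G_1(B_s)\le x$.

Let $R$ tend to infinity through the integers. For $i\in I_0$, define $k_i$ by $d_i^{k_i}\le R<d_i^{k_i+1}$, where $d_i=\deg f_i$, and consider the rescaled path
\[
w_i^R(s)=\xi_{i,k_i}(t_i(B_s)).
\]

\begin{claim}\label{claim:good}
There are $\rho,r>0$ such that, for each large $R$, the following holds on a subset of $A$ of probability at least $\PP(A)/2$. For all $i\in I_0$, the integer $k_i$ is $\rho$-good for $t_i(p)$, and the path $w_i^R$ has diameter less than $\rho/2$ after time $s(r/R)$.
\end{claim}

\begin{proof}
On $A$, the point $t_i(p)$ is the exit point from $\Omega_i$ of a Brownian motion. By Lemmas \ref{lem:onepair}(1) and \ref{lem:good}, we can fix $\rho$ so that the first condition fails with small probability.

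Since $G_1(B)$ is a positive local martingale, it exceeds $\sqrt r/R$ after time $s(r/R)$ with probability at most $\sqrt r$. Consider the set where $G_i\le M\sqrt r/R$, inside a fixed compact subset of $X_i$. There the Green function is $O(\sqrt r/R)$ by Lemma \ref{lem:onepair}(1). The function $\xi_{i,k_i}$ is bounded there and has degree $O(R)$, so its Dirichlet integral over this set is $O(R)$. Hence the expected quadratic variation of $w_i^R$ accumulated in this set is $O(\sqrt r)$.

On $A$, outside an event of probability $O(r^{1/4})$, the quadratic variation after time $s(r/R)$ is therefore at most $r^{1/4}$. Since $w_i^R$ is a time-changed planar Brownian motion, the claim follows for small $r$.
\end{proof}

Let $u_i$ be the holomorphic function with real part $G_i$, continued along the path and normalized to be real at time $s(r/R)$. Let $\beta_i^R$ be the value of $G_i/G_1$ at that time.

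\begin{claim}\label{claim:linear}
Let $L>1$ and $i\in I_0$. As $R\to\infty$, the supremum of $R|u_i-\beta_i^Ru_1|$ over the time interval $[s(r/R),s(r/(LR))]$ tends to $0$ in probability on $A$.
\end{claim}

\begin{proof}
By It\^o's formula, $\log G_1(B)$ is a local martingale minus $\frac12\int|\nabla\log G_1|^2ds$. So the integral of $|\nabla\log G_1|^2$ over the interval has expectation at most $2\log L$.

Likewise, $\log(G_i/G_1)$ is a local martingale plus $\frac12\int(|\nabla\log G_1|^2-|\nabla\log G_i|^2)\,ds$. By Proposition \ref{prop:harnack}, the local martingale converges on $A$. By the same proposition and the Cauchy--Schwarz inequality, the variation of the second term over the interval tends to $0$ in probability. Thus $G_i/G_1-\beta_i^R\to0$ uniformly on the interval, in probability on $A$.

The supremum of $RG_1$ over the interval is bounded in probability. So the real part of $R(u_i-\beta_i^Ru_1)$ tends to $0$ in the same sense. This process is a time-changed planar Brownian motion started at $0$, and such a motion is unlikely to travel a fixed distance inside a thin strip. The claim follows.
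\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Restrict $R$ to a sequence along which the convergence in Claim \ref{claim:linear} is almost sure on $A$ for every integer $L$. By Fatou's lemma, with positive probability the conclusion of Claim \ref{claim:good} holds for infinitely many of these $R$. Fix one such path, for which $p$ is generic and Claim \ref{claim:relation} applies, and keep only these $R$. The rest of the argument is deterministic, and we pass to subsequences freely.

For $i\in S$ put $g_i=f_{i,t_i(p)}$ and $\lambda_i=\lim\beta_i^Rd_i^{k_i}/R>0$. Lemma \ref{lem:rescale} gives a non-zero function $H=\sum H_i$ on a polydisk $\prod\D(w_i^*,\rho)$. After time $s(r/R)$, the associated branch sends $w_i^R(s)$ to $t_i(B_s)$, by Claim \ref{claim:good} and connectedness. Since $F$ vanishes along the end of the path, $H$ vanishes at every limit of points $(w_i^R(s_R))_{i\in S}$ with $s_R\ge s(r/R)$.

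Choose $r'<r$ as in Lemma \ref{lem:descent}, for the radius $\rho/2$. Put $s_R=s(r'/R)$ and $v_i=\lim w_i^R(s_R)$. Then $|v_i-w_i^*|\le\rho/2$, and $G_{g_i}(v_i)=\lambda_ir'$ by Claim \ref{claim:linear}. Let $w_i$ be the germs in Lemma \ref{lem:descent}.

Fix a small $\eps\in(0,r'/2)$, and let $s_R'$ be the first time after $s_R$ at which $Ru_1$ has moved by $\eps$. Then $s_R'\le s(r'/(2R))$. Let $u$ be the limit of the increments of $Ru_1$ from $s_R$ to $s_R'$, so that $|u|=\eps$. By Claim \ref{claim:linear}, the increments of $d_i^{k_i}u_i$ are $O(\eps)$ between these times, and the total increment tends to $\lambda_iu$.

Near $(t_i(p),v_i)$, the function $G_{f_{i,t}}(w)$ is the real part of a holomorphic function of $(t,w)$ whose $w$-derivative is non-zero. Along $(t_i(B_s),w_i^R(s))$, that function differs from $d_i^{k_i}u_i$ by a constant. Since $t_i(B_s)\to t_i(p)$, it follows that $w_i^R(s_R')\to w_i(u)$. Hence $H(w(u))=0$.

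As $\eps$ is arbitrary, the zeros of $H\circ w$ accumulate at $0$, so $H\circ w\equiv0$. Lemma \ref{lem:descent} gives $H(\gamma(c+\lambda\theta))=0$ for some $c$ and a set of $\theta$ of positive measure. By (V2), the $g_i$ with $i\ne0$ are non-exceptional and pairwise non-intertwined. This contradicts Proposition \ref{prop:landing}.
\end{proof}

\section{Proof of Theorem \ref{thm:M} and its corollaries}\label{sec:M}

We use the following case of \cite[Theorem 1.1]{GKNY}.

\begin{fact}\label{fact:GKNY}
Let $Z\subset\C^2$ be an irreducible curve, not a horizontal or vertical line. If $Z$ has infinitely many points $(c_1,c_2)$ at which $w^2+c_1$ and $w^2+c_2$ are both postcritically finite, then $Z$ is the diagonal.
\end{fact}

The next lemma is well known, and we include the short proof.

\begin{lemma}\label{lem:PCF}
A polynomial intertwined with a postcritically finite polynomial is postcritically finite.
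\end{lemma}

\begin{proof}
The normalized completion of the invariant curve carries a self-map $q$. Each of the two projections $\pi$ satisfies $\pi\circ q=g\circ\pi$, where $g$ is an iterate of the corresponding polynomial. It suffices to show that $q$ has a critical point with infinite orbit if and only if $g$ does. A point with infinite orbit lies on a two-sided $q$-orbit of distinct points, all but finitely many of which are unramified for $\pi$. Comparing local degrees in $\pi\circ q^k=g^k\circ\pi$ shows that this orbit contains a critical point of $q$ exactly when its image contains a critical point of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
Apply Theorem \ref{thm:main} to $n$ copies of the pair $(w^2+t,t)$, with $t_i=\Psi_\M(h_i)$ and $z_i=h_i$. If the inequality fails, then $w^2+t_i$ and $w^2+t_j$ are intertwined at very general points, for some $i\ne j$. Let $Z$ be the Zariski closure of the image of $(t_i,t_j)$. The existence of an irreducible invariant curve of given bidegree for given iterates is a constructible condition. So the two polynomials are intertwined on a dense Zariski open subset of $Z$. On that subset, one is postcritically finite exactly when the other is, by Lemma \ref{lem:PCF}.

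There are countably infinitely many postcritically finite parameters, and both projections of $Z$ are dominant. Hence $Z\ne\C^2$, and Fact \ref{fact:GKNY} shows that $Z$ is the diagonal. Thus $h_i=h_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ALW}]
Let the branch have dimension $m$. Discard its constant coordinates, and keep one coordinate from each group of equal ones. The remaining $n'$ coordinates generate a field of transcendence degree $m$. By Theorem \ref{thm:M}, they generate together with their images a field of transcendence degree at least $n'+m$. So the $n'$ images are algebraically independent, which is the first assertion. The image is an algebraic branch exactly when $n'=m$, which is the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rays}]
Parametrize the preimage of the arc by $h_1(x)$, where $x$ is real and $h_1$ is holomorphic. Put $h_2(x)=\overline{h_1(\bar x)}$. Since $\Psi_\M$ commutes with complex conjugation, both $(h_1,h_2)$ and $(\Psi_\M(h_1),\Psi_\M(h_2))$ are algebraically dependent. The four functions then generate a field of transcendence degree at most $2$. By Theorem \ref{thm:M}, $h_1=h_2$, so the arc is real.
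\end{proof}

\begin{thebibliography}{GKNY17}
\bibitem[Ax71]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.
\bibitem[BB93]{BB} P.-G. Becker and W. Bergweiler, \emph{Transcendency of local conjugacies in complex dynamics and transcendency of their values}, Manuscripta Math. 81 (1993), 329--337.
\bibitem[BD13]{BD} M. Baker and L. DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013), e3.
\bibitem[BH26]{BH} F. Bianchi and Y. M. He, \emph{Joining rigidity for rational maps}, arXiv:2609.14890.
\bibitem[DFG23]{DFG} R. Dujardin, C. Favre and T. Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[DH82]{DH} A. Douady and J. H. Hubbard, \emph{It\'eration des polyn\^omes quadratiques complexes}, C. R. Acad. Sci. Paris 294 (1982), 123--126.
\bibitem[Doo84]{Doo} J. L. Doob, \emph{Classical potential theory and its probabilistic counterpart}, Springer, 1984.
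\bibitem[FG22]{FG} C. Favre and T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Studies 214, 2022.
\bibitem[Gar83]{Gar} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983), 285--311.
\bibitem[GKNY17]{GKNY} D. Ghioca, H. Krieger, K. D. Nguyen and H. Ye, \emph{The dynamical Andr\'e--Oort conjecture: unicritical polynomials}, Duke Math. J. 166 (2017), 1--25.
\bibitem[GM93]{GM} L. Goldberg and J. Milnor, \emph{Fixed points of polynomial maps II}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 51--98.
\bibitem[G\'S00]{GS} J. Graczyk and G. \'Swiatek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000), 605--629.
\bibitem[JX23a]{JX1} Z. Ji and J. Xie, \emph{DAO for curves}, arXiv:2302.02583.
\bibitem[JX23b]{JX2} Z. Ji and J. Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.
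\bibitem[JX26]{JX3} Z. Ji and J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.
\bibitem[Lyu83]{Lyu} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983), 351--385.
\bibitem[MPT19]{MPT} N. Mok, J. Pila and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019), 945--978.
\bibitem[MS14]{MS} A. Medvedev and T. Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. 179 (2014), 81--177.
\bibitem[Na\"i57]{Nai} L. Na\"im, \emph{Sur le r\^ole de la fronti\`ere de R. S. Martin dans la th\'eorie du potentiel}, Ann. Inst. Fourier 7 (1957), 183--281.
\bibitem[Ngu13]{Ngu} K. Nguyen, \emph{Algebraic independence of local conjugacies and related questions in polynomial dynamics}, arXiv:1310.2329.
\bibitem[PT16]{PT} J. Pila and J. Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. 165 (2016), 2587--2605.
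\bibitem[Sal26]{Sal} S. Saleh, \emph{Bialgebraic geometry of B\"ottcher coordinates}, arXiv:2606.24553.
\bibitem[Sch20]{Sch} H. Schmidt, \emph{Polynomial dynamics and local analysis of small and grand orbits}, arXiv:2009.07609.
\bibitem[Smi00]{Smi} S. Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Internat. Math. Res. Notices (2000), 333--351.
\bibitem[Sul87]{Sul} D. Sullivan, \emph{Quasiconformal homeomorphisms in dynamics, topology, and geometry}, Proc. Internat. Congress of Mathematicians (Berkeley, 1986), 1216--1228.
\bibitem[SY26]{SY} S. Saleh and J. W. Yap, \emph{Degree growth of iterates of curves and likely intersections}, arXiv:2609.20580.
\bibitem[Tan90]{Tan} Tan Lei, \emph{Similarity between the Mandelbrot set and Julia sets}, Comm. Math. Phys. 134 (1990), 587--617.
\bibitem[Xie22]{Xie} J. Xie, \emph{Algebraicity criteria, invariant subvarieties and transcendence problems from arithmetic dynamics}, arXiv:2202.09032.
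\end{thebibliography}
\end{document}
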